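\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Haus}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\bn}{\overline\nabla}

\title[Bernstein theorem for equations of mean curvature type]
{A Bernstein Theorem for Nonvariational Equations of Mean Curvature Type in Three Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

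\begin{document}

\begin{abstract}
We consider graphs in $\R^4$ whose second fundamental form $A$ satisfies $a_{ij}(\nu)A_{ij}=0$, where $a$ is any smooth positive definite tensor on the closed hemisphere of unit normals. We prove that every entire graph of this kind is a hyperplane, and we obtain an interior curvature estimate that depends on neither the height nor the gradient. The equation need not come from a functional, and its ellipticity ratio is arbitrary. Together with the results of Simon in two variables and of Mooney and Yang in four, this shows that the Bernstein theorem holds for all such equations on $\R^n$ exactly when $n\le3$. The proof rests on a stability inequality for graphs, obtained by solving two linear equations on the equator of the sphere.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

This paper concerns entire graphs in $\R^{n+1}$ on which a weighted trace of the second fundamental form vanishes. Let $a$ be a smooth, positive definite, symmetric two-tensor on the closed hemisphere
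\[
 \Sph^n_+:=\{\nu\in\Sph^n:\nu\cdot e_{n+1}\ge0\}.
\]
Given $\Omega\subset\R^n$ open and $u\in C^2(\Omega)$, let $M$ be the graph of $u$, and set
\[
 W:=\sqrt{1+|Du|^2},\qquad \nu:=\frac{(-Du,1)}{W},\qquad A:=d\nu .
\]
The tangent space of $M$ is the tangent space of $\Sph^n$ at $\nu$, so we can consider the equation
\begin{equation}\label{eq:main}
 a(\nu)\cdot A:=\sum_{i,j}a_{ij}(\nu)A_{ij}=0\qquad\text{on }M,
\end{equation}
where the components are taken in an orthonormal tangent frame. In terms of $u$, it has the form $b^{ij}(Du)D_{ij}u=0$ with
\begin{equation}\label{eq:structure}
 \lambda\Bigl(|\xi|^2-\frac{(p\cdot\xi)^2}{1+|p|^2}\Bigr)
 \le b^{ij}(p)\xi_i\xi_j\le
 \Lambda\Bigl(|\xi|^2-\frac{(p\cdot\xi)^2}{1+|p|^2}\Bigr),
\end{equation}
where $0<\lambda\le\Lambda$ bound the eigenvalues of $a$. Equations satisfying \eqref{eq:structure} are said to be of mean curvature type; see \cite{SimonMCT} and \cite[Chapter~16]{GT}.

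The Bernstein problem for \eqref{eq:main} is to decide whether solutions on all of $\R^n$ must be affine. When $a$ is the round metric, \eqref{eq:main} is the minimal surface equation. The answer is then positive for $n=2$ by Bernstein, for $n=3$ by De Giorgi \cite{DeGiorgi}, for $n=4$ by Almgren \cite{Almgren}, and for $n\le7$ by Simons \cite{Simons}. It is negative for $n\ge8$ by Bombieri, De Giorgi and Giusti \cite{BDGG}. When $a=D^2\Phi$ for a one-homogeneous uniformly elliptic integrand $\Phi$, \eqref{eq:main} is the Euler--Lagrange equation of the anisotropic area $\int_M\Phi(\nu)$. In that case the answer is positive for $n=2$ by Jenkins \cite{Jenkins}, and for $n=3$ by Simon \cite{SimonExt}, who used the regularity theory for minimizers developed in \cite{SSA}. Mooney and Yang \cite{MooneyYang} found an integrand for which it is negative when $n=4$.

In higher dimensions there are positive results under further hypotheses. Simon \cite{SimonExt} treated $n\le7$ for integrands $C^3$-close to area, and Chen and Lan \cite{ChenLan} recently reduced this hypothesis to $C^2$ closeness. Du and Yang \cite{DuYang} and Yang \cite{Yang} obtained rigidity under restrictions on the growth of the gradient. All of these results concern variational equations. For nonvariational equations of mean curvature type, Simon \cite{SimonMCT}, following earlier work of Finn \cite{Finn}, proved the Bernstein theorem in two variables. His proof uses the quasiconformality of the Gauss map of a surface. To our knowledge, the remaining dimension $n=3$ has been open.

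The variational equations form a small part of the class \eqref{eq:main}. For $n=3$, the tensor $a$ modulo scalar factors consists of five free functions, whereas an integrand is a single function. A simple example is
\begin{equation}\label{eq:example}
 \sum_{I=1}^4\lambda_I\,\delta_I\nu_I=0,
 \qquad 0<\lambda_1<\lambda_2<\lambda_3<\lambda_4,
\end{equation}
where $\delta$ denotes the tangential gradient on $M$. Equal weights would give the minimal surface equation, but \eqref{eq:example} is not the equation of any elliptic integrand.\footnote{Here $a$ is the restriction of $Q=\operatorname{diag}(\lambda_I)$ to $\nu^\perp$. If $e^fa=D^2\Phi$, then $e^fa$ is a Codazzi tensor. In a frame diagonalizing $a$, this gives $a_{jj}\,\partial_kf+(Q\nu)_k=0$ for $j\ne k$. If no coordinate of $\nu$ vanishes, the three numbers $a_{jj}$ are distinct by interlacing. Hence $Q\nu$ is parallel to $\nu$, which is false.}
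For such equations there is no minimizing property to bound the area, and no second variation to bound the curvature. The linearized equation contains a first-order term of size $|A|$, which is critical under scaling and is not small. We show that in three variables the Bernstein theorem holds nonetheless.

\begin{theorem}[Bernstein theorem and curvature estimate]\label{thm:main}
Let $a$ be a smooth positive definite symmetric two-tensor on $\Sph^3_+$. Then every solution $u\in C^2(\R^3)$ of \eqref{eq:main} is affine.

More precisely, there is a constant $C$, depending only on $a$, such that every $C^2$ solution on a ball $B^3_r(x)\subset\R^3$ satisfies
\begin{equation}\label{eq:curvature}
 |A|+|\nabla\log W|\le\frac Cr\qquad\text{at the point }(x,u(x)),
\end{equation}
where $\nabla$ is the gradient on the graph.
\end{theorem}

The dimension is sharp. The example in \cite{MooneyYang} solves an equation of the form \eqref{eq:main} on $\R^4$. It yields examples for all $n>4$ by adding variables and taking any positive definite extension of $a$. Thus \emph{the Bernstein theorem holds for every equation \eqref{eq:main} on $\R^n$ if and only if $n\le3$.}

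The main step of the proof is the inequality
\begin{equation}\label{eq:intro-stability}
 \int_M\eta^2\bigl(|A|^2+|\nabla\log W|^2\bigr)\le C\int_M|\nabla\eta|^2 .
\end{equation}
We observe that the first-order term in the linearized equation has to be removed only where $M$ is close to a vertical cylinder. This leads to a linear system on the equator of $\Sph^3$, with six equations and four unknowns. Because the equator is a two-sphere, the system turns out to be solvable for every $a$. Its horizontal part is solved with an invariant density and a stream function, a device used in homogenization by Avellaneda and Lin \cite{AL}. Its vertical part is of Cauchy--Riemann type, and the cokernel vanishes by a theorem of Han, Nadirashvili and Yuan \cite{HNY} that goes back to Alexandrov.

The same computation bounds the Euclidean mean curvature in $L^2(dx)$. Subgraphs therefore have square-integrable variational mean curvature in the sense of Massari \cite{Massari}, and their limits have multiplicity one. We then follow the general scheme of \cite{DeGiorgi,SimonExt,ChenLan}: we show that a blow-down is a halfspace, and we conclude with a flatness theorem. The limits are not known to minimize a parametric functional, so we prove both steps directly. The first uses \eqref{eq:intro-stability}, and the second uses Savin's method of sliding paraboloids \cite{Savin,SavinMSS}.

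We point out the limits of the result. The coefficients depend only on the normal, and they are smooth up to the equator, as they are for a smooth parametric integrand. In two variables, \cite{SimonMCT} needs only \eqref{eq:structure} and allows dependence on $x$ and $u$. We make no claim in that generality.

Section~\ref{sec:stability} proves \eqref{eq:intro-stability}, the area bounds and the compactness lemma. Section~\ref{sec:limits} classifies the blow-downs of limits with unbounded slope. Section~\ref{sec:flatness} proves the flatness theorem and Theorem~\ref{thm:main}.

\section{Stability Inequality and Compactness}\label{sec:stability}

In this section we write the linearized equation in divergence form, up to an error that can be absorbed. From this we deduce the integral estimates and the compactness of subgraphs.

We first fix notation. From now on $n=3$, and $a$ is extended to a smooth positive definite tensor on $\Sph^3$. Positive constants $c,C$ depend only on $a$ unless stated otherwise. Points of $\R^4$ are written $X=(x,t)$, and $B_r$ and $B_r^3$ denote balls in $\R^4$ and $\R^3$. Integrals over a graph are taken with respect to $\Haus^3$, and repeated indices are summed. Solutions of class $C^2$ are smooth by Schauder theory. We set
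\[
 v:=\nu\cdot e_4,\qquad \tau:=e_4-v\nu,
\]
and regard these as defined either on $\Sph^3$ or on $M$. On $M$ we have $v=1/W>0$ and $v\,d\Haus^3=dx$.

Let $\bn$ and $\nabla$ be the connections of $\Sph^3$ and $M$. A tensor $T$ on $\Sph^3$ gives a tensor $T(\nu)$ on $M$. Both connections are obtained by projecting onto $\nu^\perp$, so
\begin{equation}\label{eq:chain}
 \nabla_i\bigl(T(\nu)\bigr)=A_{ij}\,(\bn_jT)(\nu).
\end{equation}

\begin{lemma}[Corrector]\label{lem:corrector}
There exist a smooth function $\mu>0$ and a smooth two-tensor $G$ on $\Sph^3$, with symmetric part $\mu a$, such that the following holds. If $\nu\in\Sph^3_+$ and $S$ is a symmetric two-tensor on $T_\nu\Sph^3$ with $a\cdot S=0$, then the vector
\[
 Z_k(S):=\bigl(\bn_jG_{ik}-\mu\bn_ka_{ij}\bigr)S_{ij}
\]
satisfies
\begin{equation}\label{eq:Z}
 |Z(S)|\le C\bigl(|S\tau|+v|S|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
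We first construct $\mu$ and $G$ along the equator $\Sph^2=\{v=0\}$. It is totally geodesic, and $\tau=e_4$ is its parallel unit normal. We use oriented orthonormal frames whose third vector is $\tau$. Greek indices range over $\{1,2\}$, and $\epsilon_{\alpha\beta}$ is the area form of $\Sph^2$. Tangential covariant derivatives of a tensor can then be computed block by block with the connection of $\Sph^2$.

Let $\mathcal Q$ be the rank-two bundle of symmetric tensors $S_{\alpha\beta}$ on $\Sph^2$ with $a_{\alpha\beta}S_{\alpha\beta}=0$. Equivalently, $\mathcal Q$ consists of the symmetric tensors on $T\Sph^3|_{\Sph^2}$ with $S\tau=0$ and $a\cdot S=0$. We shall arrange that
\begin{equation}\label{eq:Z-zero}
 Z(S)=0\qquad\text{for all }S\in\mathcal Q .
\end{equation}
This condition involves only tangential derivatives of $G$.

\smallskip
\emph{The horizontal components.}
The cofactor tensor $\tilde a_{\delta\beta}:=\epsilon_{\delta\alpha}\epsilon_{\beta\gamma}a_{\alpha\gamma}$ is positive definite. The operator $Lf=\tilde a_{\delta\beta}\bn_\delta\bn_\beta f$ on $\Sph^2$ has index zero, and its kernel consists of the constants. Hence the kernel of its adjoint is spanned by one smooth function $\mu$:
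\begin{equation}\label{eq:adjoint}
 \bn_\delta\bn_\beta(\mu\tilde a_{\delta\beta})=0 .
\end{equation}
If $\mu$ changed sign, there would be a smooth $g>0$ with $\int g\mu=0$. Then $Lf=g$ would be solvable, which is impossible at a maximum point of $f$. So we may take $\mu\ge0$, and the strong maximum principle gives $\mu>0$.

Define a one-form by $q_\alpha:=\epsilon_{\beta\gamma}\bn_\beta(\mu a_{\alpha\gamma})$, so that
\[
 \bn_\beta(\mu a_{\alpha\gamma})-\bn_\gamma(\mu a_{\alpha\beta})=\epsilon_{\beta\gamma}q_\alpha .
\]
Equation \eqref{eq:adjoint} says that $q$ is closed. Thus $q=-d\psi$ for a smooth function $\psi$ on $\Sph^2$. Set
\[
 G_{\alpha\gamma}:=\mu a_{\alpha\gamma}+\psi\,\epsilon_{\alpha\gamma}.
\]
For $S\in\mathcal Q$ we have $\mu(\bn_\gamma a_{\alpha\beta})S_{\alpha\beta}=\bn_\gamma(\mu a_{\alpha\beta})S_{\alpha\beta}$. Since $S$ is symmetric, it follows that
\[
 Z_\gamma(S)=\bigl(\epsilon_{\beta\gamma}q_\alpha-\epsilon_{\alpha\gamma}q_\beta\bigr)S_{\alpha\beta}=0 .
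\]

\smallskip
\emph{The vertical component.}
Let $\Pi$ be the orthogonal projection of two-tensors on $\Sph^2$ onto $\mathcal Q$. We claim that there is a smooth tangent field $Y$ on $\Sph^2$ with
\begin{equation}\label{eq:CR}
 \Pi\bigl(\bn_\beta Y_\alpha\bigr)=\Pi\bigl(\mu\bn_3a_{\alpha\beta}\bigr).
\end{equation}
If $\xi\ne0$ and $\Pi(\xi\otimes Y)=0$, then the symmetric part of $\xi\otimes Y$ is a multiple of $(a_{\alpha\beta})$. Its determinant is nonpositive, so it vanishes, and $Y=0$. Thus the left side of \eqref{eq:CR} is an elliptic operator between bundles of rank two. By the Fredholm alternative, it suffices to show that every smooth divergence-free section $S$ of $\mathcal Q$ vanishes.

Let $T$ be the cofactor tensor of such a section. It is symmetric, it satisfies the Codazzi equation, and $\tilde a\cdot T=0$. The first two properties say that $T$ is closed as an $\R^3$-valued one-form on $\Sph^2$. Write $T=dF$ with $F:\Sph^2\to\R^3$, and set $f(\nu):=F(\nu)\cdot\nu$. Then
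\[
 T_{\alpha\beta}=\bn_\alpha\bn_\beta f+f\delta_{\alpha\beta}.
\]
The one-homogeneous extension of $f$ therefore belongs to $W^{2,2}_{\rm loc}(\R^3)$ and satisfies
\[
 \bigl(\tilde a(\nu)+\nu\otimes\nu\bigr)\cdot D^2f(x)=0,\qquad \nu=x/|x|.
\]
The theorem of \cite{HNY} states that a one-homogeneous $W^{2,2}_{\rm loc}(\R^3)$ solution of a linear uniformly elliptic equation $c^{ij}(x)D_{ij}f=0$ with bounded measurable coefficients is linear. Hence $T=0$ and $S=0$, which proves the claim. We now set
\[
 G_{\alpha3}:=Y_\alpha,\qquad G_{3\alpha}:=2\mu a_{\alpha3}-Y_\alpha,\qquad G_{33}:=\mu a_{33}.
\]
The symmetric part of $G$ is $\mu a$, and \eqref{eq:CR} gives $Z_3(S)=0$ on $\mathcal Q$. This proves \eqref{eq:Z-zero}.

\smallskip
\emph{Extension.}
Extend $\mu$ to a smooth positive function on $\Sph^3$, and extend the antisymmetric part of $G$ smoothly. Along the equator, the linear map $S\mapsto Z(S)$ on symmetric tensors vanishes on the kernel of the surjective map $S\mapsto(a\cdot S,S\tau)$. By compactness,
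\[
 |Z(S)|\le C\bigl(|a\cdot S|+|S\tau|\bigr)\qquad\text{on }\Sph^2
\]
for every symmetric $S$. If $0\le v\le1/2$, parallel transport to the nearest point of the equator changes $Z$, $a$ and $\tau$ by $O(v)$. This gives \eqref{eq:Z}. For $v\ge1/2$ the inequality is trivial.
\end{proof}

For a function $f$ on $M$ we write $\diver(G\nabla f):=\nabla_i\bigl(G_{ik}(\nu)\nabla_kf\bigr)$. The coefficients are bounded, and $G(\xi,\xi)=\mu a(\xi,\xi)\ge c|\xi|^2$.

\begin{proposition}[Stability inequality]\label{prop:stability}
There is a constant $K=K(a)>0$ such that, on the graph $M$ of any solution, the function $w:=1-e^{-Kv}$ satisfies
\begin{equation}\label{eq:super}
 \diver(G\nabla w)\le-c\bigl(v|A|^2+|\nabla v|^2\bigr).
\end{equation}
Moreover, for every compactly supported Lipschitz function $\eta$ on $M$,
\begin{equation}\label{eq:stability}
 \int_M\eta^2\bigl(|A|^2+|\nabla\log v|^2\bigr)\le C\int_M|\nabla\eta|^2 .
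\end{equation}
\end{proposition}

\begin{proof}
We have $\nabla v=A\tau$ and $\nabla_i\tau_j=-vA_{ij}$. By the Codazzi equation,
\[
 \nabla_i\nabla_jv=\nabla_\tau A_{ij}-v(A^2)_{ij}.
\]
Differentiating \eqref{eq:main} along $\tau$ and using \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:jacobi}
 a_{ij}\nabla_i\nabla_jv+(\bn_ka_{ij})A_{ij}\nabla_kv+(a\cdot A^2)\,v=0 .
\end{equation}
On the other hand,
\[
 \diver(G\nabla v)=\mu a_{ij}\nabla_i\nabla_jv+A_{ij}(\bn_jG_{ik})\nabla_kv .
\]
With $Z=Z(A)$, Lemma~\ref{lem:corrector} therefore gives
\begin{equation}\label{eq:divergence}
 \diver(G\nabla v)=Z\cdot\nabla v-\mu(a\cdot A^2)\,v,
 \qquad |Z|\le C\bigl(|\nabla v|+v|A|\bigr).
\end{equation}
Since $a\cdot A^2\ge c|A|^2$ and $0<v\le1$, Young's inequality yields
\[
 \diver(G\nabla v)\le C|\nabla v|^2-c\,v|A|^2 .
\]
Now
\[
 \diver(G\nabla w)=Ke^{-Kv}\bigl(\diver(G\nabla v)-KG(\nabla v,\nabla v)\bigr),
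\]
so \eqref{eq:super} holds for a large fixed $K$. Multiplying \eqref{eq:super} by $\eta^2$, integrating by parts and using $|\nabla w|\le K|\nabla v|$, we find
\begin{equation}\label{eq:weighted}
 \int_M\eta^2\bigl(v|A|^2+|\nabla v|^2\bigr)\le C\int_M|\nabla\eta|^2 .
\end{equation}

Next multiply \eqref{eq:divergence} by $\eta^2/v$ and integrate by parts:
\[
 \int_M\mu\eta^2\bigl(a\cdot A^2+a(\nabla\log v,\nabla\log v)\bigr)
 =2\int_M\eta\,G(\nabla\eta,\nabla\log v)+\int_M\eta^2Z\cdot\nabla\log v .
\]
The first term on the right is handled by Young's inequality. For the second we use
\[
 |Z|\,|\nabla\log v|\le Cv\bigl(|A|^2+|\nabla\log v|^2\bigr).
\]
If $\delta_0=\delta_0(a)$ is small, the contribution of $\{v\le\delta_0\}$ is absorbed by the left side. The contribution of $\{v>\delta_0\}$ is bounded by \eqref{eq:weighted}. This proves \eqref{eq:stability}.
\end{proof}

Let $E:=\{(x,t):x\in\Omega,\ t<u(x)\}$ be the subgraph. Extend the normal and the Euclidean mean curvature to $\Omega\times\R$ by
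\[
 N(x,t):=\nu(x,u(x)),\qquad H(x,t):=\Tr A(x,u(x)).
\]
Then $|N|=1$ and $\diver N=H$. The divergence theorem gives
\begin{equation}\label{eq:calibration}
 \int\varphi\,d|D\chi_E|=\int_E\bigl(\varphi H+D\varphi\cdot N\bigr)\,dX
\end{equation}
for all $\varphi\in C_c^1(\Omega\times\R)$.

\begin{lemma}\label{lem:estimates}
Let $M$ be the graph of a solution on $\Omega$.
\begin{itemize}
\item[(i)] If $B^3_{4r}(x)\subset\Omega$, then for every $X=(x,t)$,
\begin{equation}\label{eq:upper}
 \int_{B_{2r}(X)}H^2\,dX\le Cr^2,\qquad \Haus^3(M\cap B_r(X))\le Cr^3 .
\end{equation}
\item[(ii)] If $X=(x,t)\in M$ and $B_r^3(x)\subset\Omega$, then
\begin{equation}\label{eq:lower}
 \Haus^3(M\cap B_r(X))\ge cr^3 .
\end{equation}
\item[(iii)] For every $k\in\R$ and every compactly supported Lipschitz function $\eta$ on $M$,
\begin{equation}\label{eq:reverse}
 \Bigl(\int_M\eta^6(k-w)_+^6\Bigr)^{1/3}\le C\int_M(k-w)_+^2|\nabla\eta|^2 .
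\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\eta\in C_c^\infty(B^3_{3r}(x))$ be a standard cutoff equal to one on $B^3_{2r}(x)$. The function $\zeta=\eta^2$, extended independently of $t$, has compact support on $M$. Multiply \eqref{eq:super} by $\zeta$ and integrate by parts twice. Using \eqref{eq:chain} and $0\le w\le Kv$, we get
\[
 c\int_M\zeta v|A|^2\le-\int_Mw\,\nabla_k(G_{ik}\nabla_i\zeta)
 \le C\int_Mv\bigl(|D^2\zeta|+|A||D\zeta|\bigr).
\]
Since $v\,d\Haus^3=dx$ and $|D\zeta|\le C\eta/r$, Young's inequality gives
\[
 \int_{B^3_{2r}(x)}|A|^2\,dx\le Cr .
\]
This implies the first inequality in \eqref{eq:upper}. The second follows by inserting a cutoff on $B_{2r}(X)$ in \eqref{eq:calibration}.

(ii) The Michael--Simon inequality \cite{MS} states that, for compactly supported Lipschitz $g\ge0$,
\[
 \Bigl(\int_Mg^{3/2}\Bigr)^{2/3}\le C\int_M\bigl(|\nabla g|+|H|g\bigr).
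\]
Apply it to $g=f^4$, and use the Cauchy--Schwarz inequality and \eqref{eq:stability}. We obtain
\begin{equation}\label{eq:sobolev}
 \Bigl(\int_Mf^6\Bigr)^{1/3}\le C\int_M\bigl(|\nabla f|^2+H^2f^2\bigr)\le C\int_M|\nabla f|^2 .
\end{equation}
Set $\Theta(s):=s^{-3}\Haus^3(M\cap B_s(X))$. Taking a cutoff for $f$ gives $\Theta(s/2)\le C\Theta(s)^3$ for $s\le r$. If $\Theta(r)$ were smaller than a constant depending on $a$, then $\Theta(2^{-i}r)$ would tend to zero. This is impossible because $M$ is smooth at $X$.

(iii) Let $f=(k-w)_+$. Testing \eqref{eq:super} with $\eta^2f$ gives
\[
 \int_M\eta^2|\nabla f|^2\le C\int_Mf^2|\nabla\eta|^2 .
\]
Now apply \eqref{eq:sobolev} to $\eta f$.
\end{proof}

The next lemma replaces the compactness theorem for minimizers. Let $U\subset\R^4$ be open. We call $(E,N,H)$ a \emph{calibrated triple} in $U$ if $E$ has locally finite perimeter in $U$, $|N|\le1$, $\diver N=H\in L^2_{\rm loc}(U)$, and \eqref{eq:calibration} holds for all $\varphi\in C_c^1(U)$. We write $\sigma_E:=|D\chi_E|$, and $\nu_E$ denotes the outer unit normal.

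\begin{lemma}[Compactness]\label{lem:compactness}
Let $(E_j,N_j,H_j)$ be calibrated triples in $U$, with $H_j$ bounded in $L^2_{\rm loc}(U)$. Then there is a calibrated triple $(E,N,H)$ such that, along a subsequence, $E_j\to E$ in $L^1_{\rm loc}$, $H_j\rightharpoonup H$ in $L^2_{\rm loc}$, and
\begin{equation}\label{eq:varifold}
 \int\Psi(X,\nu_{E_j})\,d\sigma_{E_j}\longrightarrow\int\Psi(X,\nu_E)\,d\sigma_E
 \qquad\text{for all }\Psi\in C_c(U\times\Sph^3).
\end{equation}
If $H=0$, then $E$ is locally perimeter minimizing in $U$.
\end{lemma}

\begin{proof}
By \eqref{eq:calibration}, the perimeters are locally bounded. Pass to a subsequence along which $E_j\to E$, $H_j\rightharpoonup H$, and $N_j\to N$ weakly-$*$ in $L^\infty$. Then $|N|\le1$ and $\diver N=H$. Mollifying $N$ shows that
\begin{equation}\label{eq:sub}
 \int_F\bigl(\varphi H+D\varphi\cdot N\bigr)\,dX\le\int\varphi\,d\sigma_F
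\end{equation}
for every set $F$ of locally finite perimeter and every $0\le\varphi\in C_c^1(U)$. Since $\chi_{E_j}\to\chi_E$ strongly in $L^2_{\rm loc}$, we obtain
\[
 \lim_j\int\varphi\,d\sigma_{E_j}
 =\int_E\bigl(\varphi H+D\varphi\cdot N\bigr)\,dX
 \le\int\varphi\,d\sigma_E
 \le\liminf_j\int\varphi\,d\sigma_{E_j}.
\]
Hence $(E,N,H)$ is a calibrated triple and $\sigma_{E_j}\to\sigma_E$ as Radon measures. Reshetnyak's continuity theorem \cite[Theorem~2.39]{AFP} gives \eqref{eq:varifold}.

Suppose that $H=0$ and $E\triangle F\Subset U$. Take $\varphi\ge0$ equal to one near the closure of $E\triangle F$. Then \eqref{eq:calibration} and \eqref{eq:sub} give $\int\varphi\,d\sigma_E\le\int\varphi\,d\sigma_F$, which is the minimizing property.
\end{proof}

By \eqref{eq:upper}, the lemma applies to subgraphs of solutions. In that case \eqref{eq:lower} shows that the graphs converge to $\supp\sigma_E$ locally in the Hausdorff sense.

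\section{Classification of Directed Limits}\label{sec:limits}

In this section we show that if a limit of solutions has unbounded slope, then each of its blow-downs is a vertical halfspace. Here a hyperplane or halfspace is called vertical if it is invariant under translations along $e_4$.

Let $\K$ be the family of sets $E\subset\R^4$ that are $L^1_{\rm loc}$ limits of subgraphs of solutions on balls $B^3_{R_j}$ with $R_j\to\infty$. This family is invariant under translations and dilations. By a diagonal argument it is closed under $L^1_{\rm loc}$ convergence. Lemmas~\ref{lem:estimates} and~\ref{lem:compactness} show that each $E\in\K$ belongs to a calibrated triple in $\R^4$, and that for all $r>0$,
\begin{equation}\label{eq:K}
 \begin{gathered}
 \int_{B_r(X)}H^2\,dX\le Cr^2,\qquad \sigma_E(B_r(X))\le Cr^3\qquad(X\in\R^4),\\
 \sigma_E(B_r(X))\ge cr^3\qquad(X\in\supp\sigma_E).
 \end{gathered}
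\end{equation}
Thus Lemma~\ref{lem:compactness} applies to every sequence in $\K$. The measure $\sigma_E$ has zero density at $\Haus^3$-almost every point outside the reduced boundary. The lower bound in \eqref{eq:K} therefore gives
\begin{equation}\label{eq:multiplicity}
 \sigma_E=\Haus^3\llcorner\supp\sigma_E .
\end{equation}
A \emph{blow-down} of $E$ is a limit of $\rho_i^{-1}E$ with $\rho_i\to\infty$. It again belongs to $\K$.

Each $E\in\K$ is directed, meaning that $\chi_E$ is nonincreasing in $t$. Hence $v=\nu_E\cdot e_4\ge0$ almost everywhere with respect to $\sigma_E$. We write
\[
 \sigma_E=\sigma_E^0+\sigma_E^+,\qquad
 \sigma_E^0:=\sigma_E\llcorner\{v=0\},\qquad
 \sigma_E^+:=\sigma_E\llcorner\{v>0\}.
\]
These two parts can be separated at no cost in energy. For $0<\delta<1$, let $\beta_\delta(s)$ equal $1$ for $s\le\delta^2$, equal $0$ for $s\ge\delta$, and be affine in $\log s$ in between. Let $M_j$ be graphs of solutions that approximate $E$. By \eqref{eq:stability} and \eqref{eq:upper},
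\begin{equation}\label{eq:separation}
 \limsup_j\int_{M_j\cap B_R}|\nabla\beta_\delta(v)|^2\le\frac{CR}{|\log\delta|^2}
 \qquad\text{for every }R>0 .
\end{equation}

\begin{lemma}[The vertical part]\label{lem:vertical}
Let $E\in\K$ and suppose that $\sigma_E^0\ne0$. Then $\sigma_E^0=\Haus^3\llcorner P$ for a single vertical hyperplane $P$, and $\nu_E$ is constant almost everywhere on $P$.
\end{lemma}

\begin{proof}
The argument is of the kind used for curvature varifolds \cite{Hutchinson}. Write $\sigma^0=\sigma_E^0$ and $\nu=\nu_E$. For $1\le I,J\le4$, the field
\[
 V_{IJ}(\nu):=\nu_Ie_J-\nu_Je_I
\]
is tangent to every oriented hypersurface. It is divergence free there, because $A$ is symmetric. For $h\in C^\infty(\Sph^3)$ and $\varphi\in C_c^\infty(\R^4)$, define
\[
 \ell_h(\varphi):=\int h(\nu)\,V_{IJ}(\nu)\cdot D\varphi\,d\sigma^0 .
\]
Apply the divergence theorem on $M_j$ to the field $\varphi\,h(\nu)\beta_\delta(v)V_{IJ}(\nu)$. Let $j\to\infty$ and then $\delta\to0$. By \eqref{eq:varifold} and \eqref{eq:separation},
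\begin{equation}\label{eq:ell}
 |\ell_h(\varphi)|\le\|\bn h\|_\infty\limsup_j\int_{M_j}|\varphi|\,|A| .
\end{equation}
In particular, $\ell_1=0$. Taking $J=4$ and using that $\nu_4=0$ almost everywhere with respect to $\sigma^0$, we see that the vector measure $\nu\sigma^0$ is invariant under vertical translations. The same is then true of $\sigma^0$, of $\nu$, and of every $\ell_h$.

We claim that $\ell_h=0$ for all $h$. Fix $\varphi$ with support in $B_r$, and let $L$ be large. For fixed $L$ and large $j$, covering by balls gives
\[
 \Haus^3\bigl(M_j\cap(B^3_\rho\times(-3L,3L))\bigr)\le C\rho^2L
 \qquad(0<\rho\le L).
\]
In \eqref{eq:stability} take $\eta=\eta_1(|x|)\eta_2(t)$. Here $\eta_1$ is the logarithmic cutoff between $r$ and $\sqrt L$, and $\eta_2$ is the linear cutoff between $|t|=2L$ and $|t|=3L$. Summing over dyadic annuli, we obtain
\[
 \limsup_j\int_{M_j\cap(B^3_r\times(-2L,2L))}|A|^2
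 \le\frac{CL}{\log(\sqrt L/r)}+C=o(L)
 \qquad\text{as }L\to\infty.
\]
By the Cauchy--Schwarz inequality, the corresponding integral of $|A|$ is also $o(L)$. The function
\[
 \varphi_L(X):=\int_{-L}^L\varphi(X+se_4)\,ds
\]
is bounded independently of $L$ and is supported in $B_r^3\times(-2L,2L)$. Hence \eqref{eq:ell} gives
\[
 2L\,|\ell_h(\varphi)|=|\ell_h(\varphi_L)|=o(L),
\]
which proves the claim.

By density, $\int V_{IJ}(\nu)\cdot D_X\Psi(X,\nu)\,d\sigma^0=0$ for every $\Psi\in C_c^\infty(\R^4\times\Sph^3)$. Thus the image of $\sigma^0$ under $X\mapsto(X,\nu(X))$ is invariant under the flows
\begin{equation}\label{eq:flows}
 (X,\nu)\longmapsto\bigl(X+sV_{IJ}(\nu),\nu\bigr).
\end{equation}
The vectors $V_{IJ}(\nu)$ span $\nu^\perp$. It follows that $\supp\sigma^0$ is a union of vertical hyperplanes.

We next show that $\supp\sigma_E$ cannot contain two distinct hyperplanes. If they are parallel, then by \eqref{eq:multiplicity} and Lemma~\ref{lem:compactness} the perimeter measure of a blow-down dominates twice the area measure of a hyperplane. This contradicts \eqref{eq:multiplicity} for the blow-down.

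If they are not parallel, they meet in a two-dimensional plane. Since $H^2\in L^1_{\rm loc}(\R^4)$, we have
\[
 r^{-2}\int_{B_r(X)}H^2\,dX\longrightarrow0\qquad\text{as }r\to0
\]
at $\Haus^2$-almost every point $X$; see \cite[Section~2.4.3]{EG}. Choose such a point in the intersection. The sets $r^{-1}(E-X)$ belong to calibrated triples whose third components $rH(X+r\,\cdot)$ tend to zero in $L^2_{\rm loc}$. By Lemma~\ref{lem:compactness}, a subsequence converges to a perimeter minimizer in $\R^4$ whose boundary contains two distinct hyperplanes. This is impossible, since perimeter minimizers in $\R^4$ have smooth boundary \cite[Theorem~28.1]{Maggi}.

Therefore $\supp\sigma^0$ is a single vertical hyperplane $P$. By \eqref{eq:multiplicity}, we have $\sigma_E\llcorner P=\Haus^3\llcorner P$, and $\nu$ is normal to $P$ almost everywhere on $P$. Hence $\sigma^0=\Haus^3\llcorner P$. The invariance under \eqref{eq:flows} shows that $\nu$ is constant on $P$.
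\end{proof}

The following lemma shows that steep points in the nonvertical part create new vertical area at infinity.

\begin{lemma}\label{lem:degiorgi}
Let $E\in\K$. Suppose that $\sigma_E^+\ne0$ and that the essential infimum of $v$ with respect to $\sigma_E^+$ is zero. Then every blow-down $F$ of $E$ satisfies
\begin{equation}\label{eq:gain}
 \sigma_F^0(\overline{B_1})\ge\lim_{R\to\infty}R^{-3}\sigma_E^0(B_R)+c .
\end{equation}
\end{lemma}

\begin{proof}
Write $\sigma^+=\sigma_E^+$ and $w=1-e^{-Kv}$. Apply \eqref{eq:reverse} on $M_j$ with $\eta=\varphi(1-\beta_\delta(v))$, where $\varphi\in C_c^1(\R^4)$. Let $j\to\infty$ and then $\delta\to0$. By \eqref{eq:varifold} and \eqref{eq:separation},
\begin{equation}\label{eq:reverse-limit}
 \Bigl(\int\varphi^6(k-w)_+^6\,d\sigma^+\Bigr)^{1/3}
 \le C\int(k-w)_+^2|D\varphi|^2\,d\sigma^+
 \qquad(k\in\R).
\end{equation}

We now use De Giorgi's iteration. Fix $k,R>0$, and set
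\[
 r_i:=\frac R2(1+2^{-i}),\qquad k_i:=\frac k2(1+2^{-i}),\qquad
 y_i:=\frac1{k^2R^3}\int_{B_{r_i}}(k_i-w)_+^2\,d\sigma^+ .
\]
Chebyshev's inequality gives
\[
 \sigma^+(B_{r_i}\cap\{w<k_{i+1}\})\le C4^iR^3y_i .
\]
By H\"older's inequality and \eqref{eq:reverse-limit}, with a cutoff between $B_{r_{i+1}}$ and $B_{r_i}$, it follows that
\[
 y_{i+1}\le C\,16^i\,y_i^{5/3}.
\]
Hence there is $c>0$ such that $y_0\le c$ implies $y_i\to0$. In that case $w\ge k/2$ almost everywhere in $B_{R/2}$ with respect to $\sigma^+$. By hypothesis, this conclusion is false for all large $R$. For such $R$ we therefore have
\[
 \sigma^+(B_R\cap\{w<k\})\ge R^3y_0>cR^3,
\]
and so
\[
 R^{-3}\sigma_E\bigl(\overline{B_R}\cap\{w\le k\}\bigr)\ge R^{-3}\sigma_E^0(B_R)+c .
\]
By Lemma~\ref{lem:vertical}, the first term on the right has a limit as $R\to\infty$. The set $\overline{B_1}\times\{w\le k\}$ is compact in $\R^4\times\Sph^3$. Thus \eqref{eq:varifold} shows that $\sigma_F(\overline{B_1}\cap\{w\le k\})$ is at least the right side of \eqref{eq:gain}. Letting $k\to0$ completes the proof.
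\end{proof}

\begin{proposition}\label{prop:classification}
Let $E\in\K$ with $\sigma_E\ne0$. Then either $E$ is the subgraph of a Lipschitz function on $\R^3$, or every blow-down of $E$ is a vertical halfspace.
\end{proposition}

\begin{proof}
We first claim that
\begin{equation}\label{eq:claim}
 F\in\K\ \text{ and }\ \sigma_F^0\ne0\quad\Longrightarrow\quad F\text{ is a vertical halfspace}.
\end{equation}
By Lemma~\ref{lem:vertical}, there is a vertical halfspace $F_0$ with $D\chi_{F_0}=-\nu_F\sigma_F^0$. It suffices to prove that $\sigma_F^+=0$. Suppose that $\sigma_F^+\ne0$.

If the essential infimum of $v$ with respect to $\sigma_F^+$ is zero, then Lemma~\ref{lem:degiorgi} gives a blow-down $F'$ with
\[
 \sigma_{F'}^0(\overline{B_1})\ge|B_1^3|+c .
\]
This contradicts Lemma~\ref{lem:vertical} for $F'$.

Otherwise $v\ge\delta>0$ almost everywhere with respect to $\sigma_F^+$. The function $g:=\chi_F-\chi_{F_0}$ satisfies $Dg=-\nu_F\sigma_F^+$. It is therefore nonincreasing in every direction $e$ with $|e-e_4|\le\delta$. The monotone limits
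\[
 g_\pm:=\lim_{s\to\pm\infty}g(\,\cdot+se_4)
\]
have the same property and do not depend on $t$, so they are constants. Both $\chi_{F_0}+g_+$ and $\chi_{F_0}+g_-$ are limits of translates of $\chi_F$, so they take values in $\{0,1\}$. This forces $g_+=g_-=0$. By monotonicity $g=0$, which contradicts $\sigma_F^+\ne0$. This proves \eqref{eq:claim}.

We return to $E$. If $\sigma_E^0\ne0$, then $E$ is a vertical halfspace by \eqref{eq:claim}. Suppose that $\sigma_E^0=0$. If the essential infimum of $v$ is zero, then Lemma~\ref{lem:degiorgi} and \eqref{eq:claim} show that every blow-down is a vertical halfspace. If it is positive, then $\chi_E$ is nonconstant and nonincreasing in an open cone of directions around $e_4$. In that case $E$ is the subgraph of an entire Lipschitz function.
\end{proof}

\section{Improvement of Flatness and Proof of Theorem~\ref{thm:main}}\label{sec:flatness}

In this section we show that a graph lying in a thin slab has bounded curvature, whatever the direction of the slab. We then prove Theorem~\ref{thm:main}.

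We use the interior H\"older estimate for the gradient due to Ladyzhenskaya and Ural'tseva \cite[Section~13.3]{GT}. It states that a $C^2$ solution of $b^{ij}(Dg)D_{ij}g=0$ in $B_1^3$ with $|Dg|\le L$ satisfies
\begin{equation}\label{eq:LU}
 [Dg]_{C^\alpha(B^3_{1/2})}\le C .
\end{equation}
Here $\alpha>0$ and $C$ depend only on $L$ and on the ellipticity and $C^1$ norm of $b$ on $\{|p|\le L\}$. By scaling, an entire solution with bounded gradient is affine.

\begin{lemma}[Improvement of flatness]\label{lem:improvement}
There are $\varepsilon_0,\theta\in(0,1/4]$ and $C_0\ge1$, depending only on $a$, with the following property. Let $M$ be the graph of a solution on $B_1^3$, with $0\in M$. Suppose that
\[
 M\cap B_1\subset\{|X\cdot e|\le\varepsilon\}
\]
for some $e\in\Sph^3$ and $0<\varepsilon\le\varepsilon_0$. Then there is $e'\in\Sph^3$ such that
\[
 |e'-e|\le C_0\varepsilon,\qquad
 M\cap B_\theta\subset\{|X\cdot e'|\le\varepsilon\theta/2\}.
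\]
\end{lemma}

\begin{proof}
Let $b$ be a constant symmetric matrix whose eigenvalues lie between the ellipticity constants of $a$. Choose $C_0\ge1$, depending only on these constants, such that every solution of $b\cdot D^2f=0$ in $B^3_{1/2}$ with $|f|\le1$ and $f(0)=0$ satisfies
\begin{equation}\label{eq:harmonic}
 |Df(0)|\le C_0,\qquad |f(y)-Df(0)\cdot y|\le C_0|y|^2\quad\text{for }|y|\le1/4 .
\end{equation}
Set $\theta:=1/(4C_0)$. Suppose that the lemma fails for graphs $M_j$, unit vectors $e^{(j)}$ and numbers $\varepsilon_j\to0$. Let $E_j$ be the subgraphs. We pass to subsequences without further comment.

\smallskip
\emph{Multiplicity one.}
Each of the two components of $B_1\cap\{|X\cdot e^{(j)}|>\varepsilon_j\}$ lies either in $E_j$ or in its complement. If both lay in the same set, the limit of $E_j$ would have no perimeter in $B_1$. This would contradict \eqref{eq:lower} and Lemma~\ref{lem:compactness}. After changing the sign of $e^{(j)}$ if necessary, we may assume that the component where $X\cdot e^{(j)}<0$ lies in $E_j$ and the other does not.

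Choose orthonormal coordinates $(y,z)\in\R^3\times\R$ with $z=X\cdot e^{(j)}$, whose frames converge as $j\to\infty$. Let $e$ be the limit of $e^{(j)}$. The compact sets
\[
 \Gamma_j:=\bigl\{(y,z/\varepsilon_j):(y,z)\in M_j\cap B_1,\ |y|\le1/2\bigr\}
\]
converge in the Hausdorff sense to a set $\Gamma\subset\overline{B^3_{1/2}}\times[-1,1]$. Every fiber of $\Gamma_j$ over $\overline{B^3_{1/2}}$ is nonempty. Let $f_j^-(y)$ and $f_j^+(y)$ be its least and greatest heights, and define $f^\pm$ from $\Gamma$ in the same way.

In $B_1$ the sets $E_j$ converge to a halfspace. By Lemma~\ref{lem:compactness}, the area of $M_j\cap B_1\cap\{|y|<1/2\}$ tends to $|B^3_{1/2}|$. The area formula therefore gives
\begin{equation}\label{eq:one-sheet}
 \bigl|\{f_j^-<f_j^+\}\bigr|\longrightarrow0 .
\end{equation}

\smallskip
\emph{The limiting inequalities.}
Suppose that a smooth function touches $f_j^-$ from below at $y_0\in B^3_{1/2}$. At the corresponding point of $M_j$, the tangent plane is a graph over the $y$-plane. This point is the lowest in its fiber, so $f_j^-$ is smooth near $y_0$ and $E_j$ lies below its graph. Hence
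\begin{equation}\label{eq:scaled}
 b_j(\varepsilon_jDf_j^-)\cdot D^2f_j^-=0\qquad\text{near }y_0,
\end{equation}
where $b_j(p)\to b:=a(e)$ as $j\to\infty$ and $p\to0$. The same equation holds for $f_j^+$ near points where it is touched from above, because the outer normal points upward there as well. Passing to the limit, we find that $f^-$ is lower semicontinuous, $f^+$ is upper semicontinuous, and
\begin{equation}\label{eq:viscosity}
 b\cdot D^2f^-\le0,\qquad b\cdot D^2f^+\ge0\qquad\text{in }B^3_{1/2}
\end{equation}
in the viscosity sense.

\smallskip
\emph{The two envelopes agree.}
Fix a large number $\kappa$, and let $Q(y):=\frac12y\cdot b^{-1}y$. Since $|f_j^-|\le1$, for every $\xi$ with $|\xi|\le\frac12-C\kappa^{-1/2}$ the function $f_j^-+\kappa Q(\cdot-\xi)$ attains its minimum at an interior point. Let $T_j^-$ be the compact set of all minimum points obtained in this way. The function $f_j^-$ is smooth near $T_j^-$, and on $T_j^-$ we have
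\[
 \xi=y+\kappa^{-1}b\,Df_j^-(y),\qquad |Df_j^-|\le C\kappa,\qquad D^2f_j^-+\kappa b^{-1}\ge0 .
\]
By \eqref{eq:scaled}, it follows that $|D^2f_j^-|\le C\kappa$, and then that $b\cdot D^2f_j^-\to0$ uniformly on $T_j^-$. The eigenvalues of $I+\kappa^{-1}bD^2f_j^-$ are nonnegative there. By the arithmetic--geometric mean inequality,
\[
 0\le\det\bigl(I+\kappa^{-1}bD^2f_j^-\bigr)
 \le\Bigl(1+\frac{b\cdot D^2f_j^-}{3\kappa}\Bigr)^3=1+o(1).
\]
The area formula for the map $y\mapsto\xi$ now yields
\[
 |T_j^-|\ge|B^3_{1/2}|-C\kappa^{-1/2}-o(1).
\]
The same bound holds for the analogous set $T_j^+$ of points where $f_j^+$ is touched from above. Set $T_j:=T_j^-\cap T_j^+\cap\{f_j^-=f_j^+\}$. By \eqref{eq:one-sheet},
\[
 \liminf_j|T_j|\ge|B^3_{1/2}|-C\kappa^{-1/2}.
\]
For $y\in T_j$, the two touching paraboloids give
\[
 |z'-f_j^-(y)|\le C\kappa|y'-y|\qquad\text{for all }(y',z')\in\Gamma_j .
\]
Consequently, $f^-(y)=f^+(y)$ whenever $y$ belongs to infinitely many $T_j$. The set of such points has measure at least $|B^3_{1/2}|-C\kappa^{-1/2}$. Letting $\kappa\to\infty$, we conclude that $f^-=f^+$ almost everywhere.

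By \eqref{eq:viscosity}, the functions $f^+$ and $f^-$ satisfy the sub- and super-mean value inequalities on the ellipsoids $\{Q(\cdot-y)<s\}$. Their averages agree, so $f^+\le f^-$ at every interior point. Thus, over $B^3_{1/2}$, the set $\Gamma$ is the graph of a function $f$ with $b\cdot D^2f=0$, $|f|\le1$ and $f(0)=0$. By \eqref{eq:harmonic},
\[
 |z-\varepsilon_jDf(0)\cdot y|\le\varepsilon_j\bigl(C_0\theta^2+o(1)\bigr)\le\varepsilon_j\theta/2
 \qquad\text{on }M_j\cap B_\theta
\]
for large $j$. The unit vector in the direction of $(-\varepsilon_jDf(0),1)$ then satisfies the conclusion of the lemma. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:flat}
There is $\varepsilon_1=\varepsilon_1(a)>0$ with the following property. If $M$ is the graph of a solution on $B_1^3$, with $0\in M$ and $M\cap B_1\subset\{|X\cdot e|\le\varepsilon_1\}$ for some $e\in\Sph^3$, then $|A|(0)\le C$.
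\end{lemma}

\begin{proof}
Let $X\in M\cap B_{1/4}$. If $4\varepsilon_1\le\varepsilon_0$, we can iterate Lemma~\ref{lem:improvement} on the balls $B_{\theta^k/2}(X)$. This gives unit vectors $e^{(k)}$ with $|e^{(k)}-e|\le C\varepsilon_1$ and
\[
 |(Y-X)\cdot e^{(k)}|\le2\varepsilon_12^{-k}\theta^k
 \qquad\text{for }Y\in M\cap B_{\theta^k/2}(X).
\]
Choosing $k$ according to $|Y-X|$, we obtain
\[
 |(Y-X)\cdot e|\le C\varepsilon_1|Y-X|\qquad\text{for all }X,Y\in M\cap B_{1/4}.
\]
For small $\varepsilon_1$, the projection of $M\cap B_{1/4}$ to $e^\perp$ is therefore an injective local diffeomorphism. It is proper over the disk of radius $1/8$. So $M\cap B_{1/4}$ contains the graph over this disk of a smooth function $g$ with $g(0)=0$ and $|Dg|\le1$. The function $g$ solves an equation $b^{ij}(Dg)D_{ij}g=0$ whose coefficients are controlled by $a$ on $\{|p|\le1\}$. The estimate \eqref{eq:LU} and the Schauder estimates give $|D^2g(0)|\le C$.
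\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove the bound for $|A|$ in \eqref{eq:curvature}. Suppose that it fails. After shrinking the balls, there are solutions defined near the closures of balls $B^3_{r_j}(x_j)$ with $r_j|A|(x_j)\to\infty$, where $|A|$ is regarded as a function of $x$. Choose a point that maximizes $(r_j-|x-x_j|)|A|(x)$. Translate it to the origin, and dilate so that the curvature there is one. We obtain solutions $u_j$ on $B^3_{R_j}$, with $R_j\to\infty$, whose graphs $M_j$ satisfy
\begin{equation}\label{eq:normalized}
 0\in M_j,\qquad |A_j|(0)=1,\qquad |A_j|\le2\quad\text{on }M_j .
\end{equation}
By Lemma~\ref{lem:compactness} and \eqref{eq:lower}, a subsequence of the subgraphs $E_j$ converges to a set $E\in\K$ with $0\in\supp\sigma_E$.

We claim that $E$ has a blow-down which is a halfspace. By Proposition~\ref{prop:classification}, we need only consider the case where $E$ is the subgraph of an entire Lipschitz function $u$. Every point $X$ of the graph of $u$ is a limit of points $X_j\in M_j$. By \eqref{eq:normalized}, a neighborhood of $X_j$ in $M_j$ is a graph over a disk of fixed radius in its tangent plane, with uniform $C^2$ bounds. The Schauder estimates give uniform bounds for all higher derivatives on a smaller disk. A subsequence of these pieces converges to a smooth disk through $X$. This disk satisfies \eqref{eq:main} with a normal in $\Sph^3_+$, and it is contained in the graph of $u$. By invariance of domain it is a neighborhood of $X$ in that graph, and its tangent planes are nonvertical because $u$ is Lipschitz. Hence $u$ is a smooth entire solution with bounded gradient. By \eqref{eq:LU} it is affine, and the claim follows.

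By a diagonal argument, we can pass to a subsequence and choose $\rho_j\to\infty$, with $R_j/\rho_j\to\infty$, such that $\rho_j^{-1}E_j$ converges to a halfspace. The graphs $\rho_j^{-1}M_j$ contain the origin and converge to the boundary of this halfspace locally in the Hausdorff sense. For large $j$, Lemma~\ref{lem:flat} applies to them and gives
\[
 \rho_j=\rho_j|A_j|(0)\le C .
\]
This contradiction proves the bound for $|A|$.

To bound $\nabla\log W=-\nabla\log v$, scale so that $r=1$. We now know that $|A|\le C$ on the graph over $B^3_{1/2}(x)$. Thus a neighborhood of $(x,u(x))$ is a graph over a disk of fixed radius in the tangent plane, with uniform bounds on its derivatives. On this disk, $v$ is a positive solution of the linear uniformly elliptic equation \eqref{eq:jacobi}, whose coefficients are bounded in $C^1$. The Harnack inequality and the Schauder estimates give $|\nabla v|\le Cv$ at $(x,u(x))$. This proves \eqref{eq:curvature}.

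Finally, if $u$ is entire, we let $r\to\infty$ in \eqref{eq:curvature}. Then $A\equiv0$, and $u$ is affine.
\end{proof}

\end{document}
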